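\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{frthm}{Frankl--R\"odl Theorem}
\newtheorem*{lkthm}{Lov\'asz--Kneser Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\FR}[2]{\mathrm{FR}^{#1}_{#2}}
\newcommand{\maxis}{\mathsf{Max}\text{-}\mathsf{IS}}

\begin{document}

\title{SOS lower bounds for $6$-coloring, and the Frankl--R\"odl graph}
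\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every constant~$d$ there are arbitrarily large $N$-vertex graphs with chromatic number at least $2^{(\log N)^{1/30}}$ whose $6$-colorability has no degree-$d$ sum-of-squares (SOS) refutation. In fact, all their independent sets have fractional size at most $2^{-(\log N)^{1/30}}$. The main step is a general theorem: if a graph can be $2$-colored at random so that each vertex is very likely to be far from all errors, then SOS cannot refute its $6$-colorability, however large the graph is. The same theorem shows that Frankl--R\"odl graphs are themselves SOS integrality gap instances. For $\gamma \approx c_d/\sqrt n$, degree-$d$ SOS cannot certify ``$\chi(\FR{n}{\gamma}) > 6$'', although $\chi(\FR{n}{\gamma}) = \Omega_d(\sqrt n)$. Finally, the Lov\'asz--Kneser Theorem has no constant-degree SOS proof.
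\end{abstract}

\section{Introduction}

Two classical ways to prove that a graph has large chromatic number are to show that its independent sets are small, and to appeal to the Borsuk--Ulam Theorem. The Frankl--R\"odl graphs illustrate both. When $\gamma n$ is a positive integer and $(1-\gamma)n$ is even, $\FR{n}{\gamma}$ is the graph on $\{-1,1\}^n$ joining strings at Hamming distance $(1-\gamma)n$. We write $\maxis(G)$ for the largest fractional size of an independent set in~$G$, so that $\chi(G) \geq 1/\maxis(G)$.

\begin{frthm}[\cite{FR87}]
For fixed $0<\gamma\leq 1/4$ we have $\maxis(\FR{n}{\gamma}) \leq 2^{-\Omega(n)}$.
\end{frthm}

\begin{lkthm}[\cite{Lov78}]
Let $\mathrm{KG}(n,k)$ be the disjointness graph on the $k$-subsets of $[n]$, where $n \geq 2k$. Then $\chi(\mathrm{KG}(n,k)) = n-2k+2$.
\end{lkthm}

Since $\FR{n}{\gamma}$ contains $\mathrm{KG}(n,(1-\gamma)n/2)$, the second theorem gives $\chi(\FR{n}{\gamma}) \geq \gamma n+2$, even when $\gamma$ is so small that there are large independent sets.

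\subsection{Sum-of-squares proofs of chromatic number bounds}

This paper concerns which such bounds can be proved in the sum-of-squares (SOS) system; equivalently, which can be certified by the SOS/Lasserre SDP hierarchy. For the basic SDP the limitations are severe. Graphs of Frankl--R\"odl type have chromatic number $N^{\Omega(1)}$, yet the SDP and several of its strengthenings cannot refute their $3$-colorability~\cite{KMS98,Cha02}. Following Arora and Ge~\cite{AG11}, Kauers, O'Donnell, Tan, and Zhou~\cite{KOTZ12} showed that these examples do not fool SOS: degree~$4$ certifies $\chi(\FR{n}{1/4})=\omega(1)$, and degree $O(1/\gamma)$ handles any constant~$\gamma$. They pointed out that degree~$4$ might conceivably refute the $3$-colorability of \emph{every} graph with $\chi>5$. They also asked whether Frankl--R\"odl graphs with $\gamma \approx \sqrt{(\log n)/n}$ give an SOS lower bound.

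\paragraph{Previous work on lower bounds.} Tulsiani~\cite{Tul09} proved SOS gaps for coloring, but in these the gap grows only when the number of colors does. Kothari and Manohar~\cite{KM21} turned SOS lower bounds for Independent-Set into lower bounds for coloring. Their reduction loses at least a $\log N$ factor in the number of colors, and it applies to a weaker formulation in which a vertex may receive several colors. Ciardo and \v{Z}ivn\'y~\cite{CZ22} proved unbounded gaps for a hierarchy combining linear programming with integer equations.

Very recently, coloring $3$-colorable graphs with any constant number of colors was shown to be NP-hard, by Fei, Minzer, and Wang~\cite{FMW26} and by OpenAI~\cite{OAI26b}. Reductions of this kind can usually be carried out within SOS~\cite{Tul09}. However, \cite{OAI26b} treats constant gaps, and the number of colors excluded in~\cite{FMW26} grows like a many-times iterated logarithm. The best algorithm we know of for $3$-colorable graphs uses $O(N^{0.1537})$ colors~\cite{DKYY26}. Thus these results leave open the possibility that some fixed degree of SOS distinguishes $O(1)$ colors from, say, $\log N$ colors.

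\subsection{Our results}

We rule out this possibility by a wide margin.

\begin{theorem}\label{thm:main}
For every $d$ there are infinitely many graphs $G$ such that the $6$-colorability of $G$ has no degree-$d$ SOS refutation, and yet
\[
\maxis(G) \leq 2^{-(\log N)^{1/30}}, \qquad N = |V(G)|.
\]
\end{theorem}

The number of colors and the exponent do not depend on~$d$, and the theorem holds for the standard formulation in which each vertex gets exactly one color. We have not optimized the exponent.

\paragraph{Wide graphs.} Our main tool concerns graphs that are nearly bipartite in the following sense. It is a fractional relative of the ``wide colorings'' studied by Simonyi and Tardos~\cite{ST06}.

\begin{definition}
A graph $G=(V,E)$ is \emph{$W$-wide} if there is a random function $X:V\to\Z$ such that $|X(u)+X(v)|\leq 1$ always holds for all $(u,v)\in E$, and $\Pr[|X(u)|\leq W]\leq 1/W$ for all $u \in V$.
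\end{definition}

The sign of $X$ properly $2$-colors all but a random set of vertices. Each vertex is unlikely to be in this set, or even near it. Repeating the experiment shows that $\chi(G)=O(\log N)$, and no constant bound holds. For SOS, however, a constant suffices.

\begin{theorem}\label{thm:wide}
For every $d$ there is a $W$ such that no $W$-wide graph has a degree-$d$ SOS refutation of its $6$-colorability.
\end{theorem}

The proof has three steps. In Section~\ref{sec:design} we construct a ``signed $3$-coloring'': it satisfies all the linear constraints, but it is positive semidefinite only on the vertices handled by the first few samples of~$X$. In Section~\ref{sec:wide} we show that the remaining vertices have little effect on any \emph{bounded} low-degree polynomial. Of course, the polynomials in an SOS refutation may be huge. We therefore choose, from a suitable family, the signed coloring on which they are largest, and we normalize by that value. A second palette of three colors makes the family rich enough for this to work.

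\subsubsection{Application to integrality gap instances}

\begin{corollary}\label{cor:fr}
For every $d$ there is a $c>0$ such that for $\gamma\leq c/\sqrt n$, degree-$d$ SOS cannot refute the $6$-colorability of $\FR{n}{\gamma}$, nor that of its subgraph $\mathrm{KG}(n,(1-\gamma)n/2)$.
\end{corollary}

\begin{proof}
Let $g\in\{-1,1\}^n$ be uniformly random, and let $X(u)$ be $\la g,u\ra/(2\gamma n)$ rounded toward~$0$. Adjacent $u,v$ satisfy $|\la g,u+v\ra|\leq 2\gamma n$. Also $\Pr[|X(u)|\leq W]=O(W\gamma\sqrt n)$. So for small~$c$ the graph is $W$-wide.
\end{proof}

These graphs have chromatic number at least $\gamma n+2$, which may be $\Omega_d(\sqrt n)$. So Frankl--R\"odl graphs do give SOS lower bounds, in a range of $\gamma$ slightly below the one proposed in~\cite{KOTZ12}. It also follows that the Lov\'asz--Kneser Theorem has no constant-degree SOS proof; see~\cite{ABB+15} for its complexity in Frege systems. For Borsuk graphs we get a lower bound with just three colors (Corollary~\ref{cor:borsuk}).

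A wide graph has large independent sets, so Theorem~\ref{thm:main} needs one more ingredient: a graph that is wide only in the eyes of SOS. We build one in Section~\ref{sec:gap} by adapting OpenAI's recent Vertex-Cover reduction~\cite{OAI26a}.

\section{Preliminaries}

\paragraph{The SOS proof system.} We encode the $k$-colorability of $G=(V,E)$ by the equations
\[
y_{u,c}^2=y_{u,c},\qquad \textstyle\sum_{c} y_{u,c}=1,\qquad y_{u,c}\,y_{v,c}=0\quad\text{for }(u,v)\in E.
\]
A degree-$d$ SOS refutation writes $-1$ as a sum of squares plus a polynomial combination of these equations, with all terms of degree at most~$d$. We work with the dual objects.

Let $\Sigma$ be a finite set. A real- or vector-valued function on $\Sigma^V$ is \emph{$d$-local} if it is a sum of functions each depending on at most $d$ coordinates.

\begin{definition}
A \emph{$t$-design} is a family of signed measures $L_Q$ on $\Sigma^Q$, one for each $Q\subseteq V$ with $|Q|\leq t$, that have total mass~$1$ and consistent marginals. It defines a linear functional $L$ on $t$-local functions. It is \emph{proper} if each $L_Q$ is supported on proper colorings of $G[Q]$. A $2d$-design is \emph{positive} if $L(f^2)\geq 0$ for all $d$-local~$f$. A \emph{level-$d$ pseudo-coloring} is a positive proper $2d$-design.
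\end{definition}

Applying $L$ to both sides of a refutation shows that a level-$d$ pseudo-coloring with $|\Sigma|=k$ excludes refutations of degree~$2d$. We assume $d\geq 2$ throughout. Note that for a positive $2d$-design, $L_Q$ is a probability distribution whenever $|Q|\leq d$.

\paragraph{Simple facts and lemmas.} We use without comment that rounding toward $0$ preserves the inequality $|x+y|\leq 1$.

\begin{lemma}\label{lem:dual}
Suppose $G$ has a proper $2d$-design over $\Sigma$, but no positive one. Then there is a vector-valued $d$-local $f$ such that $L(\|f\|^2)<0$ for every proper $2d$-design~$L$.
\end{lemma}

\begin{proof}
Associate to $L$ the matrix $(L(1_p1_{p'}))$, where $p,p'$ range over assignments to at most $d$ vertices. Its trace is a constant~$T$. The matrices of proper designs form an affine space, which misses the compact convex set of PSD matrices of trace~$T$. So there are a symmetric $B$ and numbers $c<c'$ such that $\la B,\cdot\ra$ equals $c$ on the affine space and exceeds $c'$ on the convex set. Then $B-(c'/T)\mathrm{Id}$ is PSD and has inner product $c-c'$ with every proper design. Factoring it gives~$f$.
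\end{proof}

The next lemma is the known bound on the fractional block sensitivity of bounded polynomials~\cite{ABK21,AB24}. We include the short proof.

\begin{lemma}\label{lem:rare}
Let $h:\{0,1\}^V\to[0,1]$ have degree at most $d$, with $h(\emptyset)=0$. If $U\subseteq V$ is random and $\Pr[u\in U]\leq\eps$ for all~$u$, then $\E[h(U)]\leq O(d^2\eps)$.
\end{lemma}

\begin{proof}
For large $n$, sampling gives sets $U_1,\dots,U_n$ that cover each $u$ at most $2\eps n$ times and satisfy $\frac1n\sum_i h(U_i)\geq\frac12\E[h(U)]$. Let $k=\lceil\frac\pi2\sqrt{2\eps n}\rceil$, and let $P(x)=\frac12-\frac12T_k(1-2x\sin^2\frac{\pi}{2k})$, where $T_k$ is the Chebyshev polynomial. Then $P(0)=0$, $P(1)=1$, and $0\leq P\leq1$ on $[0,2\eps n]$. Take independent bits $z_i$ of mean~$\rho$, and substitute $P(\sum_{i:u\in U_i}z_i)$ for the $u$th variable in the multilinear extension of~$h$. The expected value is a polynomial in $\rho$ of degree at most $dk$ which maps $[0,1]$ into $[0,1]$. Its derivative at $0$ is $\sum_i h(U_i)$, and by Markov's polynomial inequality this is at most $(dk)^2$.
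\end{proof}

\section{A signed $3$-coloring}\label{sec:design}

In this section we construct a proper design on a fixed infinite graph~$Z$, to which all sufficiently wide graphs will map. Fix $d$ and an integer $J\geq1$. The letter $C$ denotes constants depending only on $d$ and~$J$. Put $I=3d^2$, and define
\[
\delta_i=10^i\delta\ \ (0\leq i\leq I),\qquad \lambda=\delta_I,\qquad \ell=8d\lambda,\qquad r=4d\ell .
\]
The ratio $r/\delta$ does not depend on $\delta$, so we may set, in this order,
\[
n_1=J(4r/\delta+1)^{J+1},\qquad n_0=(I+1)(n_1+1),\qquad R=3n_0+6d,\qquad \delta=4R.
\]

\begin{definition}
The vertices of $Z$ are the integer tuples $z=(a,b,\phi_0;\phi_1,\dots,\phi_s)$ with $s\geq1$ and
\[
0\leq a,b\leq R,\qquad |\phi_0|\leq\ell,\qquad |\phi_j|<r\ \ (1\leq j<s),\qquad |\phi_s|=r.
\]
We call $s$ the \emph{depth} of $z$. Vertices $z,z'$ are adjacent if $|a-a'|\leq1$, $|b-b'|\leq 1$, and $|\phi_j+\phi'_j|\leq1$ for $0\leq j\leq\min(s,s')$. We call $z$ \emph{anchored} if $|\phi_0|\geq\ell/2$, and \emph{regular} if it is anchored or has $(a,b)=(0,R)$. We write $Z_J$ for the set of vertices of depth at most~$J$.
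\end{definition}

The coordinates $a,b,\phi_0$ will be used to prescribe some of the colors; the reader may ignore them at first. We record two facts about~$Z$.

First, \emph{every odd closed walk has length at least $2r$}. Indeed, let $s$ be the least depth on the walk, and start at a vertex of that depth. Then $(-1)^k\phi_s$, evaluated at the $k$th vertex, moves from $\pm r$ to $\mp r$ in steps of size at most~$1$.

Second, \emph{$Z_J$ has a $\delta$-net of size at most $n_1$}. Indeed, two vertices of equal depth whose $\phi$-coordinates differ by at most $\delta/2$ are joined by a walk of even length~$\delta/2$.

We describe $3$-colorings by height functions, as usual. A $\Z_3$-coloring of a set $Q\subseteq Z$ is \emph{legal} if it is the reduction mod~$3$ of some $h:Q\to\Z$ satisfying
\begin{equation}\label{eq:height}
|h(z)-h(z')|\leq k\ \text{ and }\ h(z)-h(z')\equiv k\!\!\pmod 2\quad\text{if a walk of length $k\leq2\ell$ joins $z,z'$.}
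\end{equation}
Legal colorings are proper.

\begin{proposition}\label{prop:Y}
There is a $\Z_3$-valued $2d$-design $Y$ on the regular vertices of $Z$ such that:
\begin{enumerate}
\item[(a)] Each $Y_Q$ has total variation at most $C$.
\item[(b)] If a coloring has nonzero weight in $Y_Q$, then its restriction to any $d$ or fewer vertices is legal. In particular, $Y$ is proper.
\item[(c)] An anchored vertex with $a=b$ and $(-1)^a=\sgn\,\phi_0$ always gets the color $a\bmod 3$.
\item[(d)] The restriction of $Y$ to $Z_J$ is positive.
\end{enumerate}
\end{proposition}

The idea is that a few vertices can always be $2$-colored consistently at short range, but only up to swapping the two colors on distant clusters. We add a random Lipschitz height function that makes these swaps invisible. On $Z_J$ this function can be truly random. Elsewhere we use the following signed substitute.

\begin{lemma}\label{lem:signed}
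For each integer $w\geq1$ there are consistent signed measures $\nu_Q$ of mass~$1$ on the functions $g:Q\to\{0,\dots,w\}$, for finite $Q\subseteq Z$, such that:
\begin{enumerate}
\item[(i)] $\nu_Q$ is supported on functions that vanish on $Z_J$ and are $1$-Lipschitz for the metric of~$Z$.
\item[(ii)] Suppose $K\subseteq Q$ has diameter at most $w$ and is at distance more than $10w$ from $(Q\setminus K)\cup Z_J$. Then $g$ is identically $0$ or identically $w$ on $K$, each with weight~$\frac12$, independently of its values on $Q\setminus K$.
\item[(iii)] $\nu_Q$ has total variation at most $(2w+2)^{|Q|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m(z)=\min(w,\dist(z,Z_J))$. For $x:Q\to\{0,\dots,w\}$ put
\[
S(x)=\{z\in Z: x(q)+\dist(q,z)<m(z)\text{ for some }q\in Q\}.
\]
Let $\kappa(x)$ be the number of components of $S(x)$ when points at distance at most $w$ are linked. If $q$ contributes any point to $S(x)$, then it contributes itself, so $\kappa(x)\leq|Q|$. Define $\nu_Q$ by its cumulative values $\nu_Q[g\leq x]=2^{-\kappa(x)}$. The weight of $g$ is then the mixed difference $\sum_{A\subseteq Q}(-1)^{|A|}2^{-\kappa(g-1_A)}$, where terms with a coordinate equal to $-1$ are omitted. This gives~(iii). A point with $x(q)=w$ contributes nothing, which gives consistency and mass~$1$.

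Suppose $g(q)>m(q)$, or $g(q)>g(q')+\dist(q,q')$ for some $q'$. Then in every term of the mixed difference, deleting $q$ leaves $S$ unchanged. So the terms cancel in pairs, proving~(i). In the situation of~(ii) we have $\kappa(x)=\kappa(x|_{Q\setminus K})+1[\min_K x<w]$, and this is the cumulative function of the stated product measure.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Y}]
\emph{Parities.} Call $\sigma:Q\to\{0,1\}$ \emph{coherent} if
\begin{itemize}
\item $\sigma(z)+\sigma(z')\equiv k\pmod2$ whenever a walk of length $k\leq\lambda$ joins $z,z'$, and
\item $(-1)^{\sigma(z)}=\sgn\,\phi_0(z)$ for all anchored $z$.
\end{itemize}
Divide $Q$ into \emph{classes} by linking points at distance at most~$\lambda$. Suppose $|Q|\leq3d$. Since $3d\lambda<2r$, the first condition can be met, uniquely up to flipping whole classes. If a class contains an anchored point, then $\phi_0$ is nonzero along all its linking walks, because $3d\lambda<\ell/2$. The sign of $\phi_0$ therefore alternates along them, so the second condition can be met too. Hence coherent functions exist, and any two differ on a union of classes with no anchored points.

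\emph{Heights.} For each $i\leq I$ let $g_i$ be drawn from Lemma~\ref{lem:signed} with $w=\delta_i$. For each $i$ and each point $y$ of the net let $\beta_{i,y}$ be a fair bit, and let $g_{i,y}(z)=\min(\delta_i,(4\delta_i-\dist(z,y))_+)$. All choices are independent, meaning that we multiply the signed measures. Set
\[
H=\sum_{i=0}^I\frac{3}{\delta_i}\Bigl(g_i+\sum_y\beta_{i,y}\,g_{i,y}\Bigr).
\]
There are at most $n_0$ terms, so $H$ is $1$-Lipschitz with values in $[0,R]$. Given $H$ and $\sigma$, let $h(z)$ be the unique integer of parity $\sigma(z)$ in $(\mu-1,\mu+1]$, where $\mu=\mathrm{median}(a,H(z),b)$. For $|Q|\leq2d$, define $Y_Q$ to be the law of $h\bmod3$, using any coherent~$\sigma$.

\emph{The choice of $\sigma$ does not matter.} At a regular unanchored vertex we have $\mu=H(z)$. There, flipping $\sigma(z)$ has the same effect on the color as changing $H(z)$ by $\pm3$.

Consider the distances between points of $Q$, together with their distances to $Z_J$. There are at most $I$ of these, so for some $i$ none lies in $(\delta_i,10\delta_i]$. Then $Q$ splits into \emph{clusters} of diameter at most $\delta_i$, at distance more than $10\delta_i$ from one another. Each class is a union of clusters. We claim that for each cluster $K$, the function $H|_Q$ contains an independent fair coin which adds $0$ or $3$ on $K$ and nothing on $Q\setminus K$.

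If $K$ is at distance more than $10\delta_i$ from $Z_J$, then $g_i$ supplies the coin, by Lemma~\ref{lem:signed}(ii). Otherwise some net point $y$ is within $3\delta_i$ of all of $K$, and at distance more than $8\delta_i$ from $Q\setminus K$. Then $\beta_{i,y}$ is the coin.

Thus flipping $\sigma$ on a cluster with no anchored points does not change the law of the colors, and $Y_Q$ is well defined. Restrictions of coherent functions are coherent, so $Y$ is a design. Properties (a) and (c) are immediate.

\emph{Property (b).} Fix an outcome $H$, and restrict to at most $d$ points. If a walk of length $k\leq\lambda$ joins $z,z'$, then $|h(z)-h(z')|<k+2$ and this difference has the parity of~$k$. So \eqref{eq:height} holds for $k\leq\lambda$. Since $2d\ell<2r$, there is a $\sigma'$ satisfying the first coherence condition with $2\ell$ in place of~$\lambda$. Add $3$ to $h$ wherever $\sigma'\neq\sigma$. The colors are unchanged, and the parities are now right for all $k\leq 2\ell$. Differences between points at distance at most $\lambda$ are unchanged, and all other differences are at most $R+5\leq\lambda$. So \eqref{eq:height} holds.

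\emph{Property (d).} We adapt Grigoriev's argument for linear equations~\cite{Gri01}. On $Z_J$ the $g_i$ vanish, so $H$ depends only on the bits~$\beta$. Let $f=\sum_Qf_Q$, where $Q\subseteq Z_J$, $|Q|\leq d$, and $f_Q$ depends only on the colors of~$Q$. View $f_Q$ as a function of $\beta$ and of arbitrary values $\sigma(z)$ at the unanchored points of $Q$, with $\sigma$ fixed as above at the anchored points. Expand it as
\[
f_Q=\sum_{A,S}c_{Q,A,S}\,(-1)^{\beta(A)}(-1)^{\sigma(S)},
\]
where $\beta(A)$ and $\sigma(S)$ denote sums over the sets $A$ and $S$.

Suppose $c_{Q,A,S}$ and $c_{Q',A,S'}$ are both nonzero, and let $K$ be a cluster of $Q\cup Q'$ with no anchored points. Flipping the coin $\beta_{i,y}$ of $K$ has the same effect on $f_Q$ and $f_{Q'}$ as flipping $\sigma$ on~$K$. Hence $|S\cap K|\equiv1[(i,y)\in A]\equiv|S'\cap K|\pmod 2$. It follows that the sign $e(S,S')=(-1)^{\sigma(S)+\sigma(S')}$ is the same for every coherent $\sigma$ on $Q\cup Q'$.

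For each $A$ that occurs, fix one nonzero coefficient $c_{Q_A,A,S_A}$. Using a coherent $\sigma$ on $Q\cup Q'\cup Q_A$, we see that $e(S,S')=e(S,S_A)\,e(S',S_A)$. Therefore
\[
Y(f^2)=\sum_A\Bigl(\sum_{Q,S}c_{Q,A,S}\,e(S,S_A)\Bigr)^2\geq0.\qedhere
\]
\end{proof}

The Borsuk graph $B(D,\eps)$ joins points $x,y$ of the sphere $S^D$ when $\|x+y\|\leq\eps$. By the Borsuk--Ulam Theorem it has finite subgraphs with chromatic number at least $D+2$.

\begin{corollary}\label{cor:borsuk}
For all $d,D$ and all sufficiently small $\eps$, every finite subgraph of $B(D,\eps)$ has a level-$d$ pseudo-coloring with $3$ colors.
\end{corollary}

\begin{proof}
Take $J=D+1$ and $\eps\leq1/(r\sqrt J)$. Let $\phi_j(x)$ be $r\sqrt J\,x_j$, rounded toward $0$ and truncated to $[-r,r]$. Some $|\phi_j(x)|$ equals~$r$. Stopping at the first such $j$ and putting $(a,b,\phi_0)=(0,R,0)$ gives a homomorphism to the regular vertices of~$Z_J$. Now pull back~$Y$.
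\end{proof}

\section{Six colors for wide graphs}\label{sec:wide}

Here we prove Theorem~\ref{thm:wide}, in the following form.

\begin{theorem}\label{thm:wide2}
For every $d$ there is a $W$ such that every finite $W$-wide graph has a level-$d$ pseudo-coloring with $6$ colors.
\end{theorem}

From now on $J=d$. Let $G=(V,E)$ be $W$-wide. We use a small parameter $\eps$, the reciprocal of an integer; the constants $C$ never depend on $\eps$, $W$, or~$G$.

\paragraph{Admissible partial colorings.} Call a partial $\Z_3$-coloring $q$ of $G$ \emph{admissible} if it is the reduction mod~$3$ of a function $h:\dom(q)\to\Z$ that takes at most $d$ distinct values and satisfies~\eqref{eq:height} for walks in~$G$. Restrictions of admissible colorings are admissible.

We may assume $0\leq h\leq R$. To arrange this, whenever two consecutive values of $h$ differ by at least $7$, subtract $6$ from all values above the gap; at the end, translate by a multiple of~$6$. Now define, with $v$ ranging over $\dom(q)$ and $v_0$ a point of $\dom(q)$ nearest to~$u$,
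\begin{gather*}
a(u)=\max\bigl(0,\max_v\,(h(v)-\dist(u,v))\bigr),\qquad b(u)=\min\bigl(R,\min_v\,(h(v)+\dist(u,v))\bigr),\\
\phi_0(u)=(-1)^{h(v_0)+\dist(u,v_0)}\,(\ell-\dist(u,v_0))_+.
\end{gather*}
If $u$ cannot reach $\dom(q)$, these are $0,R,0$. By~\eqref{eq:height} the three coordinates obey the adjacency conditions of $Z$ along edges of~$G$. On $\dom(q)$ we have $a=b=h$ and $\phi_0=(-1)^h\ell$. If $|\phi_0(u)|<\ell/2$, then $(a(u),b(u))=(0,R)$.

\paragraph{Mapping $G$ to $Z$.} Let $w_d=r$ and $w_{t-1}=(w_t+2\ell+1)/\eps$ for $t=d,\dots,1$. We take $W=w_0\geq 1/\eps$. Independently for each $j\geq1$, draw $X_j$ as in the definition of wideness, and draw uniform digits $\tau_{j,1},\dots,\tau_{j,d}\in\{0,\dots,1/\eps-1\}$. Write $\xi$ for all this randomness. Define
\[
o_{j,t}=\sum_{t'\leq t}\tau_{j,t'}(w_{t'}+2\ell+1),\qquad I_{j,t}=[o_{j,t},\,o_{j,t}+w_t].
\]
Then $[0,W]\supseteq I_{j,1}\supseteq\dots\supseteq I_{j,d}$. Given the earlier digits, different values of $\tau_{j,t}$ give intervals $I_{j,t}$ more than $2\ell$ apart. Let
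\[
\phi_j(u)=\sgn(X_j(u))\cdot\min\bigl(r,\,(|X_j(u)|-o_{j,d})_+\bigr).
\]
Almost surely every $u$ has a first $s\geq 1$ with $|\phi_s(u)|=r$. The map
\[
\pi_\xi(u)=(a,b,\phi_0;\phi_1,\dots,\phi_s)(u)
\]
is a homomorphism from $G$ to the regular vertices of~$Z$. Pull $Y$ back along $\pi_\xi$ and average over~$\xi$; call the result $Y^q$. It is a proper $2d$-design on $G$, and by Proposition~\ref{prop:Y}(c) it always agrees with $q$ on $\dom(q)$.

\paragraph{Types and patterns.} The \emph{$j$th tag} of $u$ is the largest $t$ with $|X_j(u)|\in I_{j,t}$, or $0$ if there is none. The \emph{type} of $u$ consists of $\pi_\xi(u)$ and the tags for $1\leq j\leq s$. The \emph{cell} of a type is the set of vertices having that type; it depends on~$\xi$.

A \emph{pattern} $p$ assigns colors to at most $d$ types, and its depth is the largest of their depths. There are at most $C^s$ patterns of depth $s \geq 1$. A pattern is \emph{legal} if it comes from a legal coloring of the underlying vertices of~$Z$. Write $p_\xi$ for the partial coloring of $G$ that colors the cells according to~$p$. If $p$ is legal then $p_\xi$ is admissible, since walks in $G$ map to walks in~$Z$.

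Let $\Phi$ be a vector-valued $d$-local function on partial colorings, that is, on $(\Z_3\cup\{*\})^V$. Define
\[
c_p=c_p(\xi)=\sum_{p'\subseteq p}(-1)^{|p\setminus p'|}\,\Phi(p'_\xi).
\]
This vanishes if one of the cells of $p$ is empty. Since $\Phi$ is $d$-local, M\"obius inversion gives
\begin{equation}\label{eq:mobius}
\Phi=\sum_pc_p\,1_p
\end{equation}
on all total colorings that are constant on cells, where $1_p$ indicates agreement with~$p$. By Proposition~\ref{prop:Y}(b), illegal patterns may be dropped from~\eqref{eq:mobius} when we apply $Y$ to $\Phi$ or to $\|\Phi\|^2$.

\begin{lemma}[Key Lemma]\label{lem:key}
For every $\eta>0$ there is an $\eps$, depending only on $d$ and $\eta$, with the following property. If $\|\Phi(x)\|\leq M$ for all admissible $x$, then
\[
\sum_{\substack{p\text{ legal}\\ \text{depth}\leq d}}\|c_p\|\leq CM\ \text{ for every }\xi,\qquad\qquad \sum_{\substack{p\text{ legal}\\ \text{depth}>d}}\Bigl(\E_\xi\|c_p\|^2\Bigr)^{1/2}\leq\eta M.
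\]
\end{lemma}

We postpone the proof and first deduce the theorem. We take $\eta\leq 1$. Note that with Proposition~\ref{prop:Y}(a), the lemma gives
\begin{equation}\label{eq:bounded}
\|Y^q(\Phi)\|\leq CM\qquad\text{for every admissible }q.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:wide2}]
Our six colors form two palettes $A$ and $B$, each a copy of~$\Z_3$. For admissible $q,q'$, let $L_{q,q'}$ be the design that colors $\dom(q')$ by $q'$ in palette~$B$, and colors all other vertices by $Y^q$ in palette~$A$. This design is proper.

If the theorem fails for $G$, then Lemma~\ref{lem:dual} gives a $d$-local $f$ with $L_{q,q'}(\|f\|^2)<0$ for all admissible $q,q'$. Let
\[
M=\max_{q,q'}\|L_{q,q'}(f)\|,
\]
and fix $q,q'$ attaining the maximum. Write $L=L_{q,q'}$ and $S=\dom(q')$.

For a partial coloring $x$, let $\Phi(x)$ be the signed expectation of $f$ when $\dom(x)\setminus S$ is colored by $x$ in palette~$A$, and all other vertices are colored by $Y^{q'}$ in palette~$B$. This is a $d$-local function of~$x$. When $x$ is total, $\Phi(x)$ is just the value of $f$ with $q'$ on $S$ and $x$ elsewhere. Hence
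\[
L(f)=Y^q(\Phi),\qquad L(\|f\|^2)=Y^q(\|\Phi\|^2).
\]

We claim that $\|\Phi(x)\|\leq CM$ for all admissible~$x$. To see this, exchange the roles of the palettes. Let $x_0$ be the restriction of $x$ to $\dom(x)\setminus S$. For a partial coloring $x'$, let $\Psi(x')$ be the signed expectation of $f$ when $\dom(x')\setminus\dom(x_0)$ is colored by $x'$ in palette~$B$, and all other vertices are colored by $Y^{x_0}$ in palette~$A$. Then $\Psi$ is $d$-local, and $\Phi(x)=Y^{q'}(\Psi)$. If $x'$ is admissible, then $\Psi(x')=L_{x_0,x''}(f)$ for a restriction $x''$ of $x'$, so $\|\Psi(x')\|\leq M$. The claim now follows from~\eqref{eq:bounded}.

We may therefore apply the Key Lemma to $\Phi$, with $CM$ in place of $M$. Split the legal terms of~\eqref{eq:mobius} as $\Phi_0+\Phi_1$, where $\Phi_0$ contains the patterns of depth at most~$d$. By the Key Lemma and Proposition~\ref{prop:Y}(a),
\[
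\Bigl\|L(f)-\E_\xi Y(\Phi_0)\Bigr\|\leq C\eta M,\qquad \Bigl|L(\|f\|^2)-\E_\xi Y(\|\Phi_0\|^2)\Bigr|\leq C\eta M^2.
\]
But $\Phi_0$ involves only colors of vertices in $Z_d$, where $Y$ is positive. So $Y(\|\Phi_0\|^2)\geq\|Y(\Phi_0)\|^2$ for each~$\xi$, and by Jensen's inequality
\[
L(\|f\|^2)\ \geq\ \Bigl\|\E_\xi Y(\Phi_0)\Bigr\|^2-C\eta M^2\ \geq\ (1-C\eta)M^2.
\]
For $\eta$ small in terms of $d$ this is nonnegative, a contradiction.
\end{proof}

\subsection{Proof of the Key Lemma}

For legal $p$ we always have $\|c_p\|\leq2^dM$, which gives the first bound. For the second, we show that every legal pattern $p$ of depth $s>d$ satisfies
\begin{equation}\label{eq:decay}
\E\|c_p\|^2\leq CM^2\eps^{\,s/((d+1)2^{d+1})}.
\end{equation}
As there are at most $C^s$ such patterns, the lemma follows by taking $\eps$ small.

The plan is to find many random choices on which each cell of $p$ either does not depend, or depends so strongly that it is a rare set. We then apply Lemma~\ref{lem:rare}.

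\paragraph{Choosing the hidden variables.} At least $s-d\geq s/(d+1)$ indices $1\leq j\leq s$ are not the depth of any type in~$p$. To each such $j$ we associate a \emph{hidden variable} and a nonempty set $\Delta_j$ of types of~$p$.

\medskip\noindent\textbf{Case 1:} all types of depth greater than $j$ have $\phi_j=0$. The hidden variable is $(X_j,\tau_{j,1},\dots,\tau_{j,d})$, and $\Delta_j$ is the set of types of depth greater than~$j$.

\medskip\noindent\textbf{Case 2:} some type has $0<|\phi_j|<r$. Its $j$th tag must be~$d$, or else its cell is always empty and $c_p=0$. There are at most $d-1$ other types, so there is a $t\in[d]$ such that no type has $j$th tag $t-1$. The hidden variable is $\tau_{j,t}$, and $\Delta_j$ is the set of types of depth greater than $j$ whose $j$th tag is at least~$t$.

\medskip
By the pigeonhole principle, there is a set $\mathcal J$ of at least $s/((d+1)2^{d+1})$ indices that fall in the same case and have the same set $\Delta_j=\Delta$. Let $\zeta$ denote their hidden variables, and condition on all other randomness. We verify three properties.

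\paragraph{The cells of types outside $\Delta$ do not depend on $\zeta$.} A cell does not depend on the choices made at indices beyond its depth. This settles Case~1. In Case~2 we must also consider a type whose $j$th tag is $t'\leq t-2$. Whether $u$ has this tag depends only on the digits up to $\tau_{j,t'+1}$. If it does have it, then $\phi_j(u)$ is determined by $\sgn(X_j(u))$ and by the side of $I_{j,t'+1}$ on which $|X_j(u)|$ lies. None of this involves~$\tau_{j,t}$.

\paragraph{Each vertex lies in a cell of $\Delta$ with probability at most $\eps^{|\mathcal J|}$.} In Case~1, lying in such a cell requires $|X_j(u)|\leq W$ for every $j\in\mathcal J$. In Case~2, it requires each hidden digit to take one particular value.

\paragraph{All outcomes are restrictions of one admissible coloring.} For each type $c$ in $p$, let $z_c$ be its underlying vertex of $Z$, and let $U_c$ be the union of its cells over all~$\zeta$. Suppose a walk of length $k\leq2\ell$ in $G$ joins $u\in U_c$ to $v\in U_{c'}$. We claim that a walk of length $k$ in $Z$ joins $z_c$ to~$z_{c'}$.

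In Case~1, replace $\phi_j$ by the zero function for all $j\in\mathcal J$. This gives a homomorphism $G\to Z$ which maps all of each $U_c$ to $z_c$, and the claim follows.

In Case~2, say $u$ lies in the cell of $c$ under $\zeta$, and $v$ lies in the cell of $c'$ under~$\zeta'$. If $c$ or $c'$ is outside $\Delta$, we may take $\zeta=\zeta'$. If both are in $\Delta$, then $\zeta=\zeta'$ is forced: otherwise $|X_j(u)|$ and $|X_j(v)|$ would differ by more than $2\ell$ for some~$j$, whereas $|X_j|$ changes by at most $1$ along an edge. So a single homomorphism $\pi_\xi$ maps $u,v$ to $z_c,z_{c'}$.

Now let $h$ be a height function witnessing that $p$ is legal. By the claim, giving each $U_c$ the height $h(z_c)$ is well defined (take $k=0$) and satisfies~\eqref{eq:height}. It yields an admissible coloring $q^*$ that extends $p_\xi$ for every~$\zeta$.

\paragraph{Conclusion.} Fix $p'\subseteq p$, and let $T$ be the union of the cells of $p'\setminus\Delta$. For $U\subseteq\bigcup_{c\in\Delta}U_c$ consider
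\[
\bigl\|\Phi(q^*|_{T\cup U})-\Phi(q^*|_T)\bigr\|^2 .
\]
This is a polynomial of degree at most $2d$ in the indicator vector of~$U$. It vanishes at $U=\emptyset$. It is at most $4M^2$, because every restriction of $q^*$ is admissible. Apply Lemma~\ref{lem:rare}, taking $U$ to be the union of the cells of $p'\cap\Delta$. We get
\[
\E_\zeta\bigl\|\Phi(p'_\xi)-\Phi((p'\setminus\Delta)_\xi)\bigr\|^2\leq CM^2\eps^{|\mathcal J|}.
\]
Since $\Delta\neq\emptyset$, we have $\sum_{p'\subseteq p}(-1)^{|p\setminus p'|}\Phi((p'\setminus\Delta)_\xi)=0$. Subtracting this from $c_p$ proves~\eqref{eq:decay}. \qed

\section{The integrality gap}\label{sec:gap}

We now prove Theorem~\ref{thm:main}. Fix $d$, and let $W$ be as in Theorem~\ref{thm:wide2}. The other notation of Sections~\ref{sec:design} and~\ref{sec:wide} is no longer in force. We first observe that it is enough for a graph to look wide.

\begin{lemma}\label{lem:pseudowide}
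Suppose there is a positive $2d$-design for functions $X:V\to\Sigma$, with $\Sigma\subset\Z$ finite, under which $|X(u)+X(v)|\leq1$ with probability~$1$ for each edge $(u,v)$, and $\Pr[|X(u)|\leq W]\leq\frac1{2W}$ for each~$u$. Then $G$ has a level-$d$ pseudo-coloring with $6$ colors.
\end{lemma}

\begin{proof}
Let $\mathcal U_n$ be the graph on those $x\in\Sigma^n$ having at most $n/W$ coordinates in $[-W,W]$, with $x,y$ adjacent when $\|x+y\|_\infty\leq1$. Reading a random coordinate shows that $\mathcal U_n$ is $W$-wide. So it has a level-$d$ pseudo-coloring; extend this to $\Sigma^n$ by giving the other points a fixed color.

The product of $n$ copies of the given design is a positive design for maps $V\to\Sigma^n$. Composing it with the independent design for maps $\Sigma^n\to[6]$ gives a design $L$ for maps $V\to[6]$. This design is positive. Indeed, let $f=\sum_Qf_Q$. Let $v_{Q,x}$ be the Gram vector of the event that $Q$ is mapped by $x$, and let $w_{Q,x}$ be the Gram vector of the function $c\mapsto f_Q(c\circ x)$. Then $L(f^2)=\|\sum_{Q,x}v_{Q,x}\otimes w_{Q,x}\|^2$.

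By the law of large numbers, each edge is monochromatic with probability tending to $0$ as $n\to\infty$. Positive designs form a compact set, so we may pass to a limit. In the limit each edge is monochromatic with probability $0$, and the design is proper by Cauchy--Schwarz.
\end{proof}

\subsection{The graph}

Our construction follows the Vertex-Cover reduction of~\cite{OAI26a}. From it we take the complete graph of independent constraints, the conversion of an independent set into an odd Lipschitz function, and the decoding of that function's gradient. That reduction treats constant densities and uses one coordinate per label. To reach density $e^{-K}$ with only $\exp(\mathrm{poly}(K))$ vertices, we use low-dimensional features of the labels, and we estimate everything relative to the norm of the Lipschitz function.

\begin{fact}[\cite{Gri01,Sch08}]\label{fact:xor}
There is a $c>0$ such that for all large $n$ there is a system of $O(n)$ linear equations over $\mathbb F_2$ in $n$ variables, with three distinct variables per equation, such that:
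\begin{itemize}
\item no assignment satisfies more than $2/3$ of the equations;
\item there is a positive $2\lfloor cn\rfloor$-design on the variables in which the measure for each set $Q$ is supported on assignments satisfying all equations inside~$Q$.
\end{itemize}
\end{fact}

Consider the following game. One player receives $k$ random equations and answers with a satisfying triple of bits for each. The other receives one random variable from each equation and answers with a bit for each. They win if their answers agree. By Raz's Parallel Repetition Theorem~\cite{Raz98}, the game has value at most $2^{-c'k}$ for an absolute constant $c'>0$.

Let $K$ be a large integer, and set
\[
n=K^{20},\qquad m=K^7,\qquad k=\lceil 5K/c'\rceil,\qquad D=K^{21},\qquad \gamma=K^{-3},\qquad t=c_W\sqrt m,
\]
where $c_W>0$ is a small constant depending on~$W$. Fix unit vectors $\psi(\sigma)\in\R^D$, for $\sigma\in\{0,1\}^{3km}$, whose pairwise inner products are at most $\gamma^2/2$ in absolute value. Random unit vectors work, because $D\gg km/\gamma^4$.

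A \emph{context} $\omega$ consists of a pair of questions from the game for each $1\leq i<j\leq m$. Position $i$ holds the equations, and position $j$ holds the variables. Let $Q_i$ be the list of all questions held by position~$i$. A \emph{labeling} $\sigma$ of $\omega$ chooses a winning pair of answers for each $i<j$. Let $\sigma_i\in\{0,1\}^{3km}$ be the list of answers at position~$i$, padded with zeros.

Let $\Omega$ be the space of pairs $u=(\omega,\theta)$, where $\omega$ is a uniformly random context and $\theta=(\theta_1,\dots,\theta_m)\in(\R^D)^m$ is a standard Gaussian. Put $-u=(\omega,-\theta)$, and define
\[
s_u(\sigma)=\sum_{i=1}^m\sin\la\theta_i,\psi(\sigma_i)\ra .
\]
Let $\dist(u,v)$ be the infimum of the total cost of getting from $u$ to $v$ by moves of two kinds:
\begin{enumerate}
\item Change $\theta$ and keep $\omega$. If this takes $u$ to $u'$, the cost is $\max_\sigma|s_u(\sigma)-s_{u'}(\sigma)|$.
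\item Change $\omega$, keeping $\theta$ and all but one of the lists $Q_i$. The cost is~$2$.
\end{enumerate}
Negation preserves this distance.

\begin{proposition}\label{prop:sound}
For large $K$, every measurable $S\subseteq\Omega$ with $\dist(S,-S)\geq t/2$ has measure less than $e^{-K}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Proposition~\ref{prop:sound}]
Split $\R$ into $\lceil e^{5K}\rceil$ intervals of equal Gaussian measure, and round each coordinate of $\theta$ to the median of its interval. A coordinate moves by more than $e^{-K}$ with probability at most $e^{-3K}$. So, except with probability $e^{-K}$, rounding moves a point of $\Omega$ by distance at most~$1$. Let $G_0$ be the graph on the rounded points in which $u,v$ are adjacent when $\dist(u,-v)<t$. The logarithm of its size is $O(m^2k\log n+mDK)=O(K^{29})$.

Let $x$ be drawn from the design of Fact~\ref{fact:xor}. Its values on the variables of a context determine a labeling, and hence a number $s_u(x)$. Let $X(u)$ be $s_u(x)/t$ rounded toward~$0$. Each context involves at most $3km^2$ variables, so this defines a positive $2d$-design for~$X$.

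A path of cost less than $t$ visits at most $t$ contexts, which together involve far fewer than $cn$ variables. For any $x$ satisfying all their equations, each move changes $s(x)$ by at most its cost. Hence $|X(u)+X(v)|\leq1$ with probability $1$ on each edge.

Call $u$ \emph{good} if $\Pr[|X(u)|\leq W]\leq\frac1{2W}$, and let $G$ be the subgraph induced by the good vertices. It has no loops, since a loop forces $X(u)=0$. By Lemma~\ref{lem:pseudowide}, $G$ has a level-$d$ pseudo-coloring with $6$ colors.

For fixed $\omega$ and $x$, and Gaussian $\theta$, the number $s_u(x)$ is a sum of $m$ independent copies of the sine of a standard Gaussian. By the Berry--Esseen Theorem, if $c_W$ is small then $|s_u(x)|\leq(W+1)t+1$ with probability at most $\frac1{8W}$. Allowing for rounding and using Markov's inequality, we see that at least half of the vertices of $G_0$ are good.

Finally, consider an independent set in $G$. Let $S$ be the set of points of $\Omega$ that round to it and move by at most $1$ in doing so. Then $\dist(S,-S)\geq t-2$, so $S$ has measure less than $e^{-K}$. Thus the independent set contains at most a $2e^{-K}$ fraction of $G_0$, and $\maxis(G)\leq4e^{-K}$. For large $K$ this is at most $2^{-(\log N)^{1/30}}$.
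\end{proof}

\subsection{Proof of Proposition~\ref{prop:sound}}

Suppose $S$ has measure at least $e^{-K}$. We will extract a strategy that beats the value of the game.

\paragraph{A function with small relative gradient.} Let $\beta=4K/t$, and define
\[
f(u)=\bigl(e^{-\beta\,\dist(u,S)}-e^{-K}\bigr)_+,\qquad F(u)=f(u)-f(-u).
\]
Since $f$ vanishes at distance $t/4$ or more from $S$, the two terms of $F$ have disjoint supports. Thus $F$ is odd and $\E[F^2]\geq e^{-K}$. Let $B(u)=2\beta(|F(u)|+2e^{-K})\leq1$. Then
\begin{equation}\label{eq:lip}
|F(u)-F(u')|\leq B(u)\,\dist(u,u')\ \text{ if }\dist(u,u')\leq2,\qquad\quad \E[B^2]\leq16\beta^2\E[F^2].
\end{equation}
In particular, $F$ is Lipschitz in~$\theta$. Let $g_i=\nabla_{\theta_i}F$. Using moves of the first kind, we have almost everywhere, for all $v_1,\dots,v_m\in\R^D$,
\begin{equation}\label{eq:grad}
\sum_i\la g_i,v_i\ra\leq B\cdot\max_\sigma\sum_i|\la v_i,\psi(\sigma_i)\ra| .
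\end{equation}
In particular, $\|g_i\|\leq1$.

\paragraph{Smoothing.} Let $E_j$ denote conditional expectation given $\theta$ and $(Q_i)_{i\neq j}$, and let $\mathcal L=\sum_j(\mathrm{Id}-E_j)$. Resampling under $E_j$ is a move of the second kind, so~\eqref{eq:lip} gives
\[
\la F,\mathcal LF\ra\leq\Lambda\E[F^2],\qquad\text{where }\Lambda=32m\beta^2=\Theta(K^2).
\]
The operator $P=e^{-\mathcal L/\Lambda}$ is a self-adjoint Markov operator acting only on the context, so it commutes with $\nabla_\theta$. Put $\tilde g_i=Pg_i$ and $A=\sum_i\E\la g_i,\tilde g_i\ra$. The function $P^{1/2}F$ is odd in~$\theta$. By the Gaussian Poincar\'e inequality, and then Jensen's inequality for the spectral measure of $F$,
\begin{equation}\label{eq:A}
A=\E\|\nabla_\theta P^{1/2}F\|^2\geq\la F,PF\ra\geq e^{-1}\E[F^2]\geq e^{-K-1}.
\end{equation}
Let $h_{ij}=E_j\tilde g_i$, so that $\|h_{ij}\|\leq1$. Since $P^2\preceq P$ and $\mathcal LP^2\preceq\Lambda P$, we have
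\begin{equation}\label{eq:h}
\sum_i\E\|\tilde g_i\|^2\leq A,\qquad \sum_{i,j}\E\|h_{ij}\|^2\leq mA,\qquad \sum_{i,j}\E\|\tilde g_i-h_{ij}\|^2\leq\Lambda A.
\end{equation}

\paragraph{One labeling correlates with many positions.} At each point of $\Omega$, let $\sigma^*$ attain the maximum in~\eqref{eq:grad} for $v_i=\tilde g_i$. Write
\[
a_i=|\la\tilde g_i,\psi(\sigma^*_i)\ra|,\qquad a_{ij}=|\la h_{ij},\psi(\sigma^*_i)\ra|.
\]
Then $A\leq\E[B\sum_ia_i]$. By Cauchy--Schwarz, \eqref{eq:lip}, and~\eqref{eq:A},
\[
\E\Bigl[\bigl(\textstyle\sum_ia_i\bigr)^2\Bigr]\geq\frac{A^2}{\E[B^2]}\geq\frac{Am}{e\Lambda}.
\]
We also have $a_ia_j-a_{ij}a_{ji}\leq\|\tilde g_i-h_{ij}\|\,a_j+a_{ij}\,\|\tilde g_j-h_{ji}\|$. Summing over $i\neq j$ and using Cauchy--Schwarz with~\eqref{eq:h} gives
\begin{equation}\label{eq:lower}
\sum_{i\neq j}\E[a_{ij}a_{ji}]\geq A\Bigl(\frac{m}{e\Lambda}-1-2\sqrt{\Lambda m}\Bigr)\geq\frac{Am}{3\Lambda},
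\end{equation}
where the last step uses $m\gg\Lambda^3$.

\paragraph{Decoding.} For $h\in\R^D$, let $\mathrm{List}(h)$ be the set of strings $\sigma\in\{0,1\}^{3km}$ with $|\la h,\psi(\sigma)\ra|>\gamma\|h\|$. If the list has size $z$, then summing its vectors with suitable signs gives $z^2\gamma^2\leq z+z^2\gamma^2/2$. So $z\leq2/\gamma^2$.

Let $\mathcal E_{ij}$ be the event that $\sigma_i^*\in\mathrm{List}(h_{ij})$ and $\sigma^*_j\in\mathrm{List}(h_{ji})$. Fix $\theta$ and the questions of all pairs other than $\{i,j\}$. Then $h_{ij}$ depends only on the question that position $i$ holds in the pair $\{i,j\}$, and likewise $h_{ji}$ depends only on the question held by~$j$. So the two players can each pick a random string from their own list and read off an answer. On $\mathcal E_{ij}$ they win with probability at least $\gamma^4/4$. Hence
\[
\Pr[\mathcal E_{ij}]\leq4\gamma^{-4}2^{-c'k}\leq e^{-2K}.
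\]
Outside $\mathcal E_{ij}$ we have $a_{ij}a_{ji}\leq\gamma\|h_{ij}\|\|h_{ji}\|$, and always $a_{ij}a_{ji}\leq 1$. Therefore
\[
\sum_{i\neq j}\E[a_{ij}a_{ji}]\leq\gamma mA+m^2e^{-2K}.
\]
Since $\gamma\ll1/\Lambda$ and $A\geq e^{-K-1}$, this contradicts~\eqref{eq:lower} for large~$K$. \qed

\section{Conclusions}

Several questions remain. The most immediate is whether six colors can be replaced by three in Theorems~\ref{thm:main} and~\ref{thm:wide}. We use the second palette to extend a function from total colorings to partial colorings with arbitrary domains, and we do not know how to avoid it.

Theorem~\ref{thm:main} is a lower bound for constant-degree SOS, and it does not give a hardness result. Wide graphs need not really be $6$-colorable, so Theorem~\ref{thm:wide} cannot serve as the completeness half of a reduction. Is it quasi-NP-hard to color $6$-colorable graphs with $2^{(\log N)^{\Omega(1)}}$ colors?

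Finally, the gap for the basic SDP is $N^{\Omega(1)}$, while ours is $N^{o(1)}$. Is there a polynomial gap at every constant degree, or does some constant degree of SOS refute the $3$-colorability of all graphs with chromatic number at least~$N^{0.01}$?

\end{document}
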